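\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{subsubsection}

\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bQl}{\overline{\mathbb Q}_\ell}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dimtot}{\operatorname{dimtot}}
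\newcommand{\rec}{\operatorname{rec}}
\newcommand{\an}{\mathrm{an}}

\begin{document}

\title[Twist formula with modulus]{On the twist formula with modulus for $\ell$-adic sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a twist formula in which the twisting sheaf may be wildly ramified. On a projective scheme of any dimension in characteristic $p$, if a smooth sheaf $\cG$ is everywhere less than half as ramified as a complex $\cF$ along the boundary, then $\det R\Gamma_c(\cF\otimes\cG)$ depends on $\cG$ only through its rank and determinant. This is a higher dimensional form of a theorem of Deligne and Henniart, and the factor one half is optimal. The proof rests on a stationary phase theorem for arbitrary constructible complexes.

As an application, we lift the characteristic class of $\cF$ to the Chow group of zero cycles with modulus. We compute the lift for Artin--Schreier twists.
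\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The characteristic class of an $\ell$-adic sheaf, which comes from the work of Beilinson \cite{Bei16} and T.~Saito \cite{Sai17a}, describes how its epsilon factor changes under an unramified twist. On a curve one can also twist by ramified sheaves, provided that they are much less ramified than the given sheaf. In this paper we show that this remains true in every dimension.

\subsection{Twist formulas}
\subsubsection{}
Let $U$ be a variety over a finite field $k$ of characteristic $p$. Let $\Lambda$ be $\bQl$ or a finite field of characteristic $\ell$, where $\ell\neq p$. For $\cF\in D^b_c(U,\Lambda)$, put
\[
\varepsilon(U,\cF)=\det(-\mathrm{Frob}_k;R\Gamma_c(U_{\bar k},\cF))^{-1}.
\]
We write $\rec$ for the reciprocity map, which sends a closed point to its geometric Frobenius. The following theorem settles a form of a conjecture of Kato and T.~Saito \cite[Conjecture 4.3.11]{KS08}.

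\begin{theorem}[{Umezaki--Yang--Zhao, \cite[Theorem 1.5]{UYZ}}]\label{thm:uyz}
Let $X$ be smooth and projective over $k$, and let $cc_X(\cF)\in{\rm CH}_0(X)$ be the characteristic class of $\cF\in D^b_c(X,\Lambda)$. For every smooth sheaf $\cG$ on $X$,
\[
\varepsilon(X,\cF\otimes\cG)=\varepsilon(X,\cF)^{\rank\cG}\cdot\det\cG(\rec(-cc_X(\cF))).
\]
\end{theorem}

Earlier results are due to S.~Saito \cite{SS84} for smooth sheaves, to T.~Saito \cite{Sai93} for tame sheaves, and to Vidal \cite{Vi09} for certain characters on surfaces. Yang and Zhao \cite{YZ} study the formula in families. Guignard \cite{Gui} proves a twist formula on any proper scheme over a perfect field, again for $\cG$ smooth on the whole scheme. Takeuchi \cite{Tak} gives a formula for epsilon factors of arbitrary sheaves, which holds modulo roots of unity.

\subsubsection{}
Over a local field, Deligne \cite{Del73} computes the epsilon factor of a twist by a highly ramified character. His existence proof for local constants rests on this computation. Deligne and Henniart \cite[\S4]{DH81} give the general statement: if the upper ramification breaks of $W$ are at most $\alpha$ and those of $V$ all exceed $2\alpha$, then $\varepsilon(V\otimes W)$ depends on $W$ only through its rank and determinant. Laumon's product formula \cite{Lau87} turns this into a global statement on curves. We know of no earlier result of this kind in arbitrary dimension.

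\subsection{Twist formula with modulus}
\subsubsection{}\label{setting}
Now let $k$ be any field of characteristic $p$. Let $X$ be a projective scheme over $k$, let $D\subset X$ be a closed subscheme, and put $U=X\setminus D$. We assume no smoothness.

Following Abbes and Saito \cite{AS02}, we measure ramification on small balls. A \emph{test field} is an algebraically closed field $C\supset k$, complete for a non-trivial absolute value which is trivial on $k$. For $x\in X(C)$, let $|D|(x)\in[0,1]$ be the largest absolute value at $x$ of the local equations of $D$. For $r<1$, let $B(x,r)$ be the closed ball of radius $r$ around $x$ in the Berkovich space $X_C^{\an}$ (see \ref{balls}).

\begin{definition}\label{def:main}
(1) A smooth sheaf $\cG$ on $U$ is \emph{bounded by $D$} if it is constant on each connected component of $B(x,r)$, for all test fields $C$, all $x\in U(C)$ and all $r<|D|(x)$.

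(2) A complex $\cF\in D^b_c(U,\Lambda)$ is \emph{wild beyond $2D$} if there is a rational number $s>2$ such that
\begin{equation}\label{eq:wild}
R\Gamma\big(B(x,|D|(x)^s),\cF\big)=0
\end{equation}
for all test fields $C$ and all $x\in U(C)$ with $|D|(x)<1$.
\end{definition}

Suppose that $X$ is smooth over a perfect field and that $D=\sum m_iD_i$ is a divisor. Then (1) says exactly that the non-logarithmic slopes of $\cG$ at the generic point of $D_i$ are at most $m_i$ (Proposition \ref{prop:slopes}). Condition (2) holds for smooth sheaves of any rank whose ramification is non-degenerate with all slopes along $D_i$ greater than $2m_i$ (Example \ref{ex:nondeg}). It is also preserved by proper push-forward (Proposition \ref{prop:stable}). Our main result is the following.

\begin{theorem}[Twist formula with modulus]\label{thm:main}
Let $\cF\in D^b_c(U,\Lambda)$ be wild beyond $2D$. Let $\cG_1$ and $\cG_2$ be smooth sheaves on $U$ bounded by $D$, of the same rank and with $\det\cG_1\cong\det\cG_2$. Then $\cF\otimes\cG_1$ and $\cF\otimes\cG_2$ have the same Euler characteristic, and
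\[
\det R\Gamma_c(U_{\bar k},\cF\otimes\cG_1)\cong\det R\Gamma_c(U_{\bar k},\cF\otimes\cG_2)
\]
as characters of the absolute Galois group of $k$.
\end{theorem}

The number $2$ cannot be replaced by a smaller one (Example \ref{ex:sharp}). For $D=\emptyset$ the conditions on ramification are empty. On a curve our hypothesis is slightly stronger than that of Deligne and Henniart, because non-logarithmic slopes exceed the upper breaks by $1$. We do not prove a logarithmic variant.

Since $k$ is arbitrary, the theorem also gives a relative twist formula in the spirit of \cite{YZ}. Indeed, smooth sheaves of rank $1$ on a connected normal base are isomorphic as soon as they are isomorphic at the generic point.

\subsection{Characteristic class with modulus}
\subsubsection{}
Let ${\rm CH}_0(X|D)$ be the Chow group of zero cycles with modulus of Kerz and S.~Saito \cite{KeS16}. Their class field theory puts Theorem \ref{thm:main} in the shape of Theorem \ref{thm:uyz}.

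\begin{corollary}\label{cor:class}
Let $k$ be finite of odd characteristic and $\Lambda=\bQl$. Let $X$ be smooth, projective and connected, and let $D$ be an effective divisor whose support has simple normal crossings. For each $\cF\in D^b_c(U,\Lambda)$ wild beyond $2D$, there is a unique class $cc_{X|D}(\cF)\in{\rm CH}_0(X|D)$ such that
\[
\varepsilon(U,\cF\otimes\cG)=\varepsilon(U,\cF)^{\rank\cG}\cdot\det\cG(\rec(-cc_{X|D}(\cF)))
\]
for every $\cG$ bounded by $D$. It has the following properties.
\begin{enumerate}
\item Its image in ${\rm CH}_0(X)$ is the characteristic class of the extension of $\cF$ by zero.
\item If $g\colon(X,D)\to(Y,E)$ is a morphism of such pairs with $D=g^*E$, then $g_*cc_{X|D}(\cF)=cc_{Y|E}(Rg_*\cF)$.
\end{enumerate}
\end{corollary}

\subsubsection{}
Let $\cL(f)$ be the Artin--Schreier sheaf of a function $f$ with a non-characteristic pole of order greater than $2D$. In Theorem \ref{thm:AS} we show that the class of $\cF\otimes\cL(f)$ is the zero cycle $(CC(\cF),df)_{T^*U}$. For instance, let $f$ be a polynomial in $n$ variables, of degree $d$ prime to $p$, whose leading form defines a smooth hypersurface. Let $\cG$ be any smooth sheaf on $\bA^n$ whose slopes at infinity are at most an integer $m$, where $2\le m<d/2$. Then
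\begin{equation}\label{eq:poly}
\frac{\varepsilon(\bA^n,\cL(f)\otimes\cG)}{\varepsilon(\bA^n,\cL(f))^{\rank\cG}}
=\prod_{df(x)=0}\det(\mathrm{Frob}_x;\cG)^{(-1)^{n+1}\mu_x},
\end{equation}
where $\mu_x$ is the Milnor number of $f$ at the closed point $x$.

\subsection{Method}
\subsubsection{}
The proofs of the unramified formula reduce to finitely many points, near which $\cG$ is constant. When $\cG$ is ramified, some of these points lie on $D$. So we have to locate the cohomology more precisely.

We twist by a generic Gaussian sheaf with a parameter $\mu$. For odd $p$ this is $\cL(\mu^2q)$ with $q$ quadratic. Theorem \ref{thm:phase} says that for $|\mu|>1$, the cohomology of the twist of \emph{any} constructible complex on the unit polydisc is concentrated on finitely many balls of radius $|\mu|^{-1}$. Roughly speaking, there are then two cases. If $|D|>|\mu|^{-1}$ on such a ball, then $\cG$ is constant on it. Otherwise $|D|^s<|\mu|^{-2}$, so the Gaussian sheaf is constant on the balls in \eqref{eq:wild}, and the contribution vanishes. This is where the number $2$ comes from.

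The idea of deforming by an oscillating sheaf and comparing determinants at $0$ and $\infty$ is Laumon's \cite{Lau87}, and Abe \cite{Abe} uses such deformations in higher dimension. Induction by pencils is used in \cite{UYZ,Gui}. The Fourier transform on non-archimedean spaces goes back to Ramero \cite{Ram98}. In dimension one, Abbes and Saito \cite{AS10} carry out stationary phase by blowing up, for suitable induced characters. The main new ingredient here is Theorem \ref{thm:phase}, which requires no description of the ramification.

\subsection*{Notation and Conventions}
\begin{enumerate}
\item Smooth sheaves have constant rank. Complexes on subschemes are extended by zero, and we often omit pull-backs from the notation.
\item We enlarge $\Lambda$ so that it contains the $p^2$-th roots of unity. We fix a non-trivial character of $\mathbb F_p$, and write $\cL(f)$ for the associated Artin--Schreier sheaf of a function $f$.
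\item If $\Lambda=\bQl$, each complex $\cK$ is given with a model over the ring of integers $(\cO,\mathfrak m)$ of a finite extension of $\mathbb Q_\ell$. For a smooth sheaf the model is a lattice. The conditions of being constant, acyclic or locally acyclic, including those of Definition \ref{def:main}, are imposed on all reductions modulo $\mathfrak m^n$. The last two can be checked modulo $\mathfrak m$. We let $SS(\cK)$ and $CC(\cK)$ be the singular support and the characteristic cycle of the reduction modulo $\mathfrak m$. Cohomology of analytic spaces is defined by taking the limit over $n$ and extending scalars. Thus it suffices to prove vanishing statements for finite $\Lambda$.
\item For tuples we put $|x|=\max|x_i|$, $\xi\cdot x=\sum\xi_ix_i$ and $a^2x=(a_i^2x_i)_i$.
\end{enumerate}

\section{Ramification on balls}

\subsection{Cohomology of balls}
\subsubsection{}\label{balls}
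Let $C$ be a test field, with valuation ring $\cO_C$ and residue field $\widetilde C$. Radii are taken in $|C^\times|$. Let $X$ be projective over $k$. A point $x\in X(C)=X(\cO_C)$ has a reduction $\bar x\in X(\widetilde C)$. For a closed subscheme $Z\subset X$, let $|Z|(x)$ be the maximum of $|g(x)|$ for $g$ in the ideal of $Z$ at $\bar x$. The diagonal of $X\times X$ gives in this way an ultrametric distance $d(x,y)$. For $r<1$, the ball $B(x,r)$ is the affinoid domain $d(x,\cdot)\le r$ in $X_C^\an$.

Morphisms over $k$ do not increase $d$, and closed immersions preserve it. We have $|g^{-1}Z|=|Z|\circ g$ for a morphism $g$, and
\begin{equation}\label{eq:lip}
|Z|(y)\le\max(|Z|(x),d(x,y)).
\end{equation}
So $|Z|$ is constant on $B(x,r)$ when $r<|Z|(x)$. If $X$ is smooth, \'etale coordinates $t$ at $\bar x$, defined over $k$, identify $B(x,r)$ with the polydisc $|t-t(x)|\le r$. In an affine space, $B(x,r)$ and $B^\circ(x,r)$ denote closed and open polydiscs of any radius.

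\subsubsection{}\label{facts}
We call a complex $\cK$ \emph{acyclic} on an analytic space $W$ if $R\Gamma_c(W,\cK)=0$. For compact $W$ we have $R\Gamma_c=R\Gamma$. We use the following facts.
\begin{enumerate}
\item[(E1)] The functor $Rg_!$ commutes with base change, satisfies the projection formula, and agrees with the algebraic one on analytifications. Cohomology with compact support has localization triangles and is invariant under extension of test fields. Poincar\'e duality holds on open polydiscs. See \cite[\S\S5 and 7]{Ber93}.
\item[(E2)] Let $\mathcal Y$ be separated and of finite presentation over $\cO_C$, and let $W$ be the generic fiber of its formal completion. Then $R\Gamma(W,\cK)=R\Gamma(\mathcal Y_{\widetilde C},\Psi\cK)$ for $\cK\in D^b_c(\mathcal Y_C,\Lambda)$, where $\Psi$ denotes nearby cycles \cite[\S5]{Ber94}. The functor $\Psi$ preserves constructibility and perversity, and commutes with external products and with extension of test fields \cite[Corollary 4.2 and Lemma 6.3]{HS23}.
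\item[(E3)] If $g\colon\mathcal Y\to\mathcal Z$ is universally locally acyclic relatively to $\cK$, then $\Psi(\cK\otimes g^*\cT)\cong\cK\otimes g^*\Psi\cT$ for $\cT\in D^b_c(\mathcal Z_C,\Lambda)$ \cite[Th.\ finitude, Appendice, 2.10]{SGA}.
\item[(E4)] The sheaf $\cL(bt)$ is constant on the closed disc $B(0,r)$ if $|b|r<1$, and acyclic on it otherwise. It is constant on $B^\circ(0,r)$ if $|b|r\le1$, and acyclic on it otherwise.
\end{enumerate}
For (E4), note that the Artin--Schreier covering splits in the first cases and is again a disc in the others (cf.\ \cite{Ram98}). More generally, the pull-back of a smooth sheaf on $\bA^1_{\mathbb F_p}$ by a function $g$ with $|g|<1$ is constant.

\begin{lemma}[Averaging]\label{lem:av}
Let $P$ be smooth and projective over $k$, let $W\subset P_C^\an$ be an analytic domain, and let $\rho\colon W\to(0,1)$ be continuous. Assume that the inequality $d(x,y)\le\rho(x)$ defines an analytic domain $Z\subset W\times W$. Assume also that for every point $x$ of $W$ with values in a test field containing $C$, the ball $B(x,\rho(x))$ lies in $W$, the function $\rho$ is constant on it, and $\cK$ is acyclic on it. Then $\cK$ is acyclic on $W$.
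\end{lemma}

The assumption on $Z$ will be evident in each application.

\begin{proof}
The relation $Z$ is symmetric. Both projections $Z\to W$ are topologically proper, and their geometric fibers are the balls $B(x,\rho(x))$. A closed polydisc has the cohomology of a point, so $R{\rm pr}_{2!}{\rm pr}_2^*\cK\cong\cK$. By assumption $R{\rm pr}_{1!}{\rm pr}_2^*\cK=0$. Hence $R\Gamma_c(W,\cK)=R\Gamma_c(Z,{\rm pr}_2^*\cK)=0$.
\end{proof}

\begin{lemma}\label{lem:poisson}
Let $t\colon W\to\bA^{n,\an}_C$ be a morphism of separated analytic spaces, and let $\cK$ be a complex on $W$. On the dual affine space, with coordinates $\zeta$, put $\widehat\cK=R{\rm pr}_{2!}(\cK\otimes\cL(\zeta\cdot t))$. For $x,\xi\in C^n$ and any radius $r$,
\[
R\Gamma_c\big(t^{-1}B(x,r),\cK\otimes\cL(\xi\cdot t)\big)\cong R\Gamma_c\big(B^\circ(\xi,r^{-1}),\widehat\cK\otimes\cL(-\zeta\cdot x)\big)(n)[2n].
\]
\end{lemma}

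\begin{proof}
Compute the cohomology of $\cK\otimes\cL(\zeta\cdot(t-x))$ on $W\times B^\circ(\xi,r^{-1})$ by the two projections. By (E4), the direct image on $W$ vanishes outside $t^{-1}B(x,r)$. Over that subset, $\cL((\zeta-\xi)\cdot(t-x))$ is constant.
\end{proof}

\subsection{Bounded sheaves and wild complexes}

\begin{proposition}\label{prop:slopes}
Let $X$ be smooth and projective over a perfect field, and let $D=\sum m_iD_i$ with $m_i\ge1$. A smooth sheaf $\cG$ on $U$ is bounded by $D$ if and only if, for each $i$, its non-logarithmic slopes at the generic point of $D_i$ are at most $m_i$.
\end{proposition}

\begin{proof}
Let $V\to U$ be the Galois covering defined by $\cG$, or by one of its reductions. Let $x_i\in U(C)$ be given by an embedding of the local field of $X$ at $D_i$ into a test field. The inverse images in $V$ of the balls around $x_i$ are the tubular neighborhoods which define the ramification groups (\cite{AS02}, \cite[\S2]{Sai17b}). So the slopes along $D_i$ are less than a rational number $c>1$ if and only if $V$ splits over $B(x_i,|D_i|(x_i)^c)$. This proves that the condition is necessary.

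For the converse we work on an affine open subscheme $X'$, with \'etale coordinates $t$ and an equation $\sigma$ of $D$. Let $A$ be the normalization of $\cO(X')$ in $V$. For $g\in A$, the divided derivatives $\partial^{[\alpha]}g$ belong to $A[1/\sigma]$. The formal section of $V\to U$ through a point $v$ above $x$ sends $g$ to
\begin{equation}\label{eq:taylor}
\sum_\alpha(\partial^{[\alpha]}g)(v)\,(t-t(x))^\alpha.
\end{equation}
For $x=x_i$, this series converges and is bounded by $1$ on each ball of radius less than $|\sigma(x_i)|$. By Cauchy's inequalities, $\sigma^{|\alpha|}\partial^{[\alpha]}g$ has no pole at any generic point above $D$. As $A$ is normal, this function belongs to $A$. Now let $x\in X'(\cO_C)$ be arbitrary with $\sigma(x)\ne0$. Then \eqref{eq:taylor} converges on $B(x,r)$ for all $r<|\sigma(x)|$, and defines a section through $v$. So $V$ splits there.
\end{proof}

\begin{example}\label{ex:nondeg}
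Suppose moreover that the support of $D$ has simple normal crossings. Let $\cF$ be a smooth sheaf on $U$ whose ramification is non-degenerate in the sense of \cite[Definition 3.1]{Sai17b}. This is automatic on a curve. \'Etale locally, $\cF$ is a sum of isoclinic sheaves. Consider a summand of slope $R=\sum r_iD_i$ with $r_i>1$, and put $|R|=\prod|D_i|^{r_i}$. The ball $B(x,|R|(x))$ is the generic fiber of the completed fiber at $x$ of the dilatation used in \emph{loc.\ cit.} Non-degeneracy says that on this ball the summand is a sum of sheaves $\cL(\zeta\cdot t)$ with $|\zeta|=|R|(x)^{-1}$, the directions of the $\zeta$ being the characteristic forms. So it is acyclic there by (E4). If $r_i>2m_i$ for all summands and all $i$, then $\cF$ is wild beyond $2D$ by Lemma \ref{lem:av}. This example is not used in the proofs below.
\end{example}

\begin{proposition}\label{prop:stable}
In the setting of \ref{setting}, let $\cF$ be wild beyond $2D$, with exponent $s$.
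\begin{enumerate}
\item If $\cG$ is bounded by $D$, then $\cF\otimes\cG$ satisfies \eqref{eq:wild}.
\item If $X$ is closed in a projective scheme $P$, then \eqref{eq:wild} holds for the balls of $P$, at all $x\in P(C)$ with $0<|D|(x)<1$.
\item If $X$ is smooth, $g\colon X\to Y$ is a morphism to a projective scheme and $D=g^{-1}E$, then $Rg_*\cF$ is wild beyond $2E$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) On each connected component of the ball, $\cF$ is acyclic and $\cG$ is constant.

(2) If the ball meets $X$, we can take its center in $X$. By \eqref{eq:lip} this does not change $|D|(x)$.

(3) The inverse image of $B(y,|E|(y)^s)$ is a union of balls of the same radius, on which $|D|=|E|(y)$. Apply Lemma \ref{lem:av}.
\end{proof}

\subsection{Transversal pull-back}
\subsubsection{}\label{SS}
Let $P$ be smooth and projective over $k$, purely of dimension $n$, and let $\cK\in D^b_c(P,\Lambda)$. We recall some results of \cite{Bei16}. The singular support $SS(\cK)\subset T^*P$ is closed, conical and purely of dimension $n$. A morphism $g\colon Y\to P$ from a smooth scheme is \emph{$SS(\cK)$-transversal} if $dg$ kills no non-zero covector of $SS(\cK)$. In that case $SS(g^*\cK)\subset dg(SS(\cK))$. If $f\colon P\to Y$ is a morphism to a smooth scheme, then $df$ maps every covector of $SS(Rf_*\cK)$ into $SS(\cK)$ at some point of the fiber. A morphism $f$ from an open subscheme of $P$ to a smooth scheme is universally locally acyclic relatively to $\cK$ wherever $df$ maps no non-zero covector into $SS(\cK)$. The last statement does not require $P$ to be projective.

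\begin{lemma}[Non-stationary phase]\label{lem:nonstat}
Let $x\in P(C)$, let $t$ be \'etale coordinates at $\bar x$, and let $r<1$. Let $\zeta=b\omega\in C^n$, where $|\omega|=1$ and $|b|r\ge1$. If the covector $\bar\omega\cdot dt$ at $\bar x$ is not in $SS(\cK)$, then $\cK\otimes\cL(\zeta\cdot t)$ is acyclic on $B(x,r)$.
\end{lemma}

\begin{proof}
Let $V\subset P$ be the domain of $t$. By \ref{SS}, the morphism
\[
V\times\bA^n\to\bA^1\times\bA^n,\qquad(y,\omega')\mapsto(\omega'\cdot t(y),\omega')
\]
is universally locally acyclic relatively to $\cK$ where $\omega'\ne0$ and $\omega'\cdot dt\notin SS(\cK)$. Choose an affine open neighborhood of $\bar x$ in $V_{\widetilde C}$ on which $\bar\omega\cdot dt\notin SS(\cK)$. Let $W$ be the affinoid domain of points which reduce into it.

A point $\zeta'$ of $B^\circ(\zeta,r^{-1})$, over any test field, has the form $b\omega'$ with $\bar\omega'=\bar\omega$. Since $|b|>1$, the nearby cycles of $\cL(bu)$ vanish on the affine $u$-line \cite[1.3.1.2]{Lau87}. By (E3), applied to the function $\omega'\cdot t$, and by (E2), the complex $\cK\otimes\cL(\zeta'\cdot t)$ is acyclic on $W$. Lemma \ref{lem:poisson} now shows that $\cK\otimes\cL(\zeta\cdot t)$ is acyclic on $W\cap t^{-1}B(t(x),r)$. The ball $B(x,r)$ is open and closed in this space, because $t$ is \'etale.
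\end{proof}

\begin{proposition}\label{prop:pull}
Let $g\colon Y\to P$ be an $SS(\cK)$-transversal morphism of smooth projective schemes. If $\cK$ is acyclic on $B(g(y),r)$, then $g^*\cK$ is acyclic on $B(y,r)$. In particular, if $X\subset P$, if $\cF$ is wild beyond $2D$ and if $g$ is $SS(\cF)$-transversal, then $g^*\cF$ is wild beyond $2g^{-1}D$.
\end{proposition}

\begin{proof}
The assertion is clear for the projection $Y\times P\to P$. Using the graph of $g$, we may therefore assume that $g$ is a closed immersion. Choose \'etale coordinates such that $Y$ is defined by $t'=(t_1,\dots,t_c)=0$. Let $B$ be the ball in $P$.

We claim that $\cK\otimes\cL(\zeta\cdot t')$ is acyclic on $B$ for every $\zeta$, over any test field. If $|\zeta|r<1$, the second factor is constant and this is the assumption. If $|\zeta|r\ge1$, it is Lemma \ref{lem:nonstat}. Hence $\cK\otimes\cL(\zeta\cdot t')$ is acyclic on $B\times\bA^{c,\an}$. Its direct image with compact support on $B$ is $\cK|_{B\cap Y}(-c)[-2c]$, which proves the first assertion. The second follows by Proposition \ref{prop:stable}(2).
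\end{proof}

\section{Stationary phase}

In this section $\Lambda$ is finite.

\subsection{Gaussian sheaves}
\subsubsection{}
If $p$ is odd, put $\gamma(t)=\cL(t^2/2)$. If $p=2$, let $\gamma(t)$ be the Artin--Schreier--Witt sheaf attached to the Witt vector $(t,0)$ and to a faithful character of $\mathbb Z/4$. In both cases $\gamma$ is smooth of rank $1$ on $\bA^1_{\mathbb F_p}$, has Swan conductor $2$ at infinity, and satisfies
\begin{equation}\label{eq:gamma}
\gamma(t+u)\cong\gamma(t)\otimes\gamma(u)\otimes\cL(tu).
\end{equation}
It follows that $\gamma(at)\otimes\gamma(a't)^{-1}$ has Swan conductor $2$ whenever $a^2\ne a'^2$. For tuples we write $\gamma(at)=\bigotimes_i\gamma(a_it_i)$.

\subsubsection{}\label{gauss}
Fix a test field $C_0$ and an element $\mu\in C_0$ with $h=|\mu|^{-1}<1$. For a test field $C\supset C_0$ and $a,\xi\in\cO_C^M$, define a sheaf on $\bA^M_C$ by
\[
\cT_{a,\xi}=\gamma(\mu at)\otimes\cL(\mu^2\xi\cdot t).
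\]
For $x\in C^M$ and $v=t-x$, formula \eqref{eq:gamma} gives
\begin{equation}\label{eq:expand}
\cT_{a,\xi}\cong\gamma(\mu av)\otimes\cL\big(\mu^2(\xi+a^2x)\cdot v\big).
\end{equation}
We call a tuple in $\cO_C$ \emph{generic} over a subfield if its residues are algebraically independent over the residue field of that subfield. Generic tuples exist after enlarging $C$.

\begin{theorem}[Stationary phase]\label{thm:phase}
Let $\cK\in D^b_c(\bA^M_{C_0},\Lambda)$, and let $(a,\xi)\in\cO_C^{2M}$ be generic over $C_0$. There is an integer $n$ with the following property. For every test field $\Omega\supset C$, there are at most $n$ balls $B(x,h)$, with $x\in\cO_\Omega^M$, on which $\cK\otimes\cT_{a,\xi}$ is not acyclic. For each of them and each $r>h$, the ball $B(x,r)$ contains a point of $C^M$.
\end{theorem}

The proof compares two facts about a perverse $\cK$. Only finitely many balls have cohomology in degree $0$ (Lemma \ref{lem:finite}). A ball which has any cohomology acquires some in degree $0$ when the Gaussian sheaf is made generic with respect to that ball (Lemma \ref{lem:active}). The difficulty is that the ball depends on $a$, so that $a$ need not be generic with respect to it. We overcome this with a second, independent Gaussian sheaf.

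\subsection{Cohomology in degree zero}

\begin{lemma}\label{lem:nv}
Let $\kappa\subset\kappa'$ be algebraically closed fields of characteristic $p$, and let the entries of $a,\theta\in\kappa'^M$ be algebraically independent over $\kappa$. For every non-zero perverse sheaf $\cP$ on $\bA^M_\kappa$,
\[
H^0\big(\bA^M_{\kappa'},\cP\otimes\gamma(au)\otimes\cL(\theta\cdot u)\big)\ne0.
\]
\end{lemma}

\begin{proof}
Let $q\colon\bA^M\to\bA^{M-1}$ forget the last coordinate. Over the algebraic closure of $\kappa(a_M,\theta_M)$, put
\[
\cP'=Rq_*\big(\cP\otimes\gamma(a_Mu_M)\otimes\cL(\theta_Mu_M)\big).
\]
This is a geometric generic fiber of a partial Fourier transform. So it is perverse, and we may replace $Rq_*$ by $Rq_!$ \cite[1.3.1.1 and 1.3.2.3]{Lau87}. By induction on $M$, it suffices to show that $\cP'\ne0$.

Restrict $\cP$ to the geometric fiber of $q$ over a generic point of the image of its support. The result is a non-zero perverse sheaf, up to shift. By base change we are reduced to $M=1$. Let $e$ be the generic rank of $\cP$. The Grothendieck--Ogg--Shafarevich formula gives
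\[
\chi(\cP')={\rm Sw}_\infty-e+\sum_{u\in\bA^1}\dimtot\phi_u(\cP).
\]
Here ${\rm Sw}_\infty$ is the Swan conductor of the twisted sheaf, and $\phi_u(\cP)$ is the space of vanishing cycles. The last sum is non-negative, and it is positive if $e=0$.

Let $V$ be an irreducible constituent of the inertia representation of $\cP$ at infinity. In any extension of $\kappa$, at most two values of $a$ make the break of $V\otimes\gamma(au)$ less than $2$. These values are therefore in $\kappa$. Our $a$ is not one of them, and $\cL(\theta u)$ has break $1$. Hence ${\rm Sw}_\infty\ge2e$ and $\chi(\cP')>0$.
\end{proof}

\subsubsection{}\label{active}
In the rest of this subsection, $\cK$ is a perverse sheaf on $\bA^M_{C_0}$. For $x,\eta\in\cO_C^M$, consider the perverse sheaf
\[
\Psi_{x,\eta}=\Psi\big(\cK(x+\mu^{-1}u)\otimes\cL(\mu\eta\cdot u)\big)
\]
on the special fiber of $\bA^M_{\cO_C}$, with coordinates $u$. We call $(x,\eta)$ \emph{active} if $\Psi_{x,\eta}\ne0$. This is invariant under extension of $C$. Changing $x$ and $\eta$ by vectors of absolute value at most $h$ changes $\Psi_{x,\eta}$ by a translation and a twist of rank $1$. So it preserves the property of being active.

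Suppose that $\xi+a^2x=\eta+\mu^{-1}\theta$ with $\theta\in\cO_C^M$. Then \eqref{eq:expand} and (E2) give
\begin{equation}\label{eq:ball}
R\Gamma(B(x,h),\cK\otimes\cT_{a,\xi})\cong R\Gamma\big(\bA^M_{\widetilde C},\Psi_{x,\eta}\otimes\gamma(\bar au)\otimes\cL(\bar\theta\cdot u)\big).
\end{equation}
Lemma \ref{lem:nv} therefore has the following consequence.

\begin{lemma}\label{lem:active}
Let $(x,\eta)$ be active, with entries in a test field $C_1\supset C_0$. Let $(a,\theta)$ be generic over $C_1$, and put $\xi=\eta-a^2x+\mu^{-1}\theta$. Then $H^0(B(x,h),\cK\otimes\cT_{a,\xi})\ne0$. \qed
\end{lemma}

\begin{lemma}\label{lem:finite}
Let $(a,\xi)$ be generic over $C_0$. Let $n(a)$ be the generic rank of the Fourier transform of $\cK\otimes\gamma(\mu at)$. Over any test field, at most $n(a)$ balls $B(x,h)$ satisfy $H^0(B(x,h),\cK\otimes\cT_{a,\xi})\ne0$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be this Fourier transform, without shift, as in Lemma \ref{lem:poisson}. Since $\mathcal N[M]$ is perverse, $\mathcal N$ is a smooth sheaf of rank $n(a)$ in degree $0$ outside a hypersurface defined over $C_0(a)$. As $\xi$ is generic over $C_0(a)$, a non-zero polynomial over that field has no zero on $B^\circ(\xi,1)$. So $\mathcal N$ is smooth on $B^\circ=B^\circ(\mu^2\xi,h^{-1})$.

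By Lemma \ref{lem:poisson} and Poincar\'e duality, $H^0(B(x,h),\cK\otimes\cT_{a,\xi})$ is dual to ${\rm Hom}_{B^\circ}(\mathcal N,\cL(\zeta\cdot x))$. By (E4), the sheaves $\cL(\zeta\cdot x)$ attached to distinct balls are not isomorphic on $B^\circ$. A smooth sheaf of rank $n(a)$ has at most $n(a)$ non-isomorphic quotients of rank $1$.
\end{proof}

\begin{lemma}\label{lem:rational}
Let $C_1$ be a test field, $\cK'\in D^b_c(\bA^M_{C_1},\Lambda)$ and $j\in\mathbb Z$. Suppose that over each test field $\Omega\supset C_1$, at most $n$ balls $B(x,h)$ with $x\in\cO_\Omega^M$ satisfy $H^j(B(x,h),\cK')\ne0$. Then each coordinate $x_i$ of such an $x$ satisfies $\inf_{c\in C_1}|x_i-c|\le h$.
\end{lemma}

\begin{proof}
Suppose that the infimum is $\delta>h$. Choose $y_0,\dots,y_n\in\Omega$ with $|y_\nu-x_i|<\delta$ and with mutual distances greater than $h$. We have $|y_\nu-c|=|x_i-c|$ for all $c\in C_1$. So $x_i\mapsto y_\nu$ defines an isometry $C_1(x_i)\to C_1(y_\nu)$. By amalgamation of valued fields, these isometries extend to isometric embeddings $\sigma_\nu$ of $\Omega$ into one test field containing $\Omega$. The $n+1$ balls $B(\sigma_\nu(x),h)$ are distinct and have non-zero $H^j$. This is a contradiction.
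\end{proof}

\subsection{Proof of Theorem \ref{thm:phase}}
\subsubsection{}
By Lemma \ref{lem:rational}, it suffices to bound the number of balls. Passing to perverse cohomology, we may assume that $\cK$ is perverse. We show that $n=n(a)$ works.

Let $B(x,h)$ be a ball over $\Omega$ on which $\cK\otimes\cT_{a,\xi}$ is not acyclic, and put $\eta=\xi+a^2x$. By \eqref{eq:ball}, the pair $(x,\eta)$ is active. We first prove:
\begin{itemize}
\item[$(*)$] After enlarging $\Omega$, there are a test field $C_1$ with $C_0\subset C_1\subset\Omega$ and an active pair $(x',\eta')$ over $C_1$, such that $|x'-x|\le h$, $|\eta'-\eta|\le h$, and $a$ is generic over $C_1$.
\end{itemize}

\subsubsection{}
Choose $(a',\theta')$ generic over $\Omega$, and enlarge $\Omega$ to contain it. Put
\[
\xi'=\eta-a'^2x+\mu^{-1}\theta'.
\]
Let $\kappa=\widetilde C_0$, and let $Z\subset\bA^{2M}_\kappa$ be the closure of the point $z=(\bar x,\bar\eta)$. The morphism
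\[
\bA^M\times Z\to\bA^{2M},\qquad(b,y,\omega)\mapsto(b,\omega-b^2y)
\]
is dominant, because it sends $(\bar a,z)$ to $(\bar a,\bar\xi)$. It sends the generic point $(\bar a',z)$ to $(\bar a',\bar\xi')$. Hence $(a',\xi')$ is generic over $C_0$. By Lemma \ref{lem:active},
\begin{equation}\label{eq:second}
H^0(B(x,h),\cK\otimes\cT_{a',\xi'})\ne0.
\end{equation}

By Zorn's lemma, choose $C_1$ maximal among the subfields of $\Omega$ which contain $C_0(a',\xi')$ and have residue field algebraic over $\kappa(\bar a',\bar\xi')$. By maximality, $C_1$ is algebraically closed and complete. Moreover, the distance from any $y\in\Omega$ to $C_1$ is attained. Indeed, suppose that it is not. Given $c_1,\dots,c_m\in C_1$, there is then $c\in C_1$ with $|y-c|<|y-c_i|$ for all $i$, so that each $(y-c_i)/(c-c_i)$ has residue $1$. Factoring rational functions, we see that $C_1(y)$ has the same residue field as $C_1$. This contradicts maximality.

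Now apply Lemmas \ref{lem:finite} and \ref{lem:rational} to \eqref{eq:second}. We obtain $x'\in\cO_{C_1}^M$ with $|x'-x|\le h$. The vector $\eta'=\xi'+a'^2x'$ has entries in $C_1$ and satisfies $|\eta'-\eta|\le h$. So $(x',\eta')$ is active.

It remains to show that $a$ is generic over $C_1$. The point $z=(\bar x',\bar\eta')$ is algebraic over $\kappa(\bar a',\bar\xi')$, so $\kappa(z,\bar a')$ has transcendence degree at most $2M$ over $\kappa$. As $\bar a'$ is independent over $\kappa(z)$, we get $\dim Z\le M$. On the other hand, $\kappa(z,\bar a)$ contains $\kappa(\bar a,\bar\xi)$, which has transcendence degree $2M$. Hence $\bar a$ is algebraically independent over $\kappa(z)$. Since $\bar a'$ is independent over $\kappa(z,\bar a)$, the tuple $\bar a$ is also independent over $\kappa(z,\bar a')$. This field contains $\kappa(\bar a',\bar\xi')$, over which $\widetilde C_1$ is algebraic. This proves $(*)$.

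\subsubsection{}
Take finitely many distinct balls on which $\cK\otimes\cT_{a,\xi}$ is not acyclic. Enlarge $\Omega$ so that $(*)$ holds for each of them. Choose $\theta$ generic over $\Omega$, and put $\xi''=\xi+\mu^{-1}\theta$. For each of our balls we have, with the notation of $(*)$,
\[
\xi''=\eta'-a^2x'+\mu^{-1}\theta'',\qquad\theta''\in\theta+\cO_\Omega^M.
\]
The pair $(a,\theta'')$ is generic over $C_1$. By Lemma \ref{lem:active}, the complex $\cK\otimes\cT_{a,\xi''}$ has non-zero $H^0$ on each of our balls. But $(a,\xi'')$ has the same residues as $(a,\xi)$, so it is generic over $C_0$. By Lemma \ref{lem:finite}, there are at most $n(a)$ balls. \qed

\section{Twist formula with modulus}

In this section we prove Theorem \ref{thm:main}, by induction on the dimension of the closure of the support of $\cF$. The induction runs over all base fields. There is nothing to prove if $\cF=0$.

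\subsection{Generic pencils}
\subsubsection{}
We call a virtual finite dimensional representation of a group \emph{negligible} if it has rank $0$ and trivial determinant. Negligible elements form an ideal of the representation ring. They are stable under induction from subgroups of finite index, since in rank $0$ the determinant of an induction is given by the transfer.

Put $\cK_j=\cF\otimes\cG_j$, and write $\cK$ for the formal difference $\cK_1-\cK_2$. We have to show that $R\Gamma_c(U_{\bar k},\cK)$ is negligible. We may replace $k$ by the perfect closure of a purely transcendental extension. Indeed, this preserves the hypotheses, and the new absolute Galois group surjects onto the old one.

\subsubsection{}\label{pencils}
Embed $X$ in $\bP^N$ with $N\ge2$, and put $M=2N$. After such an extension of $k$, choose linear forms $\alpha_1,\beta_1,\dots,\alpha_M,\beta_M$ whose coefficients are algebraically independent over the original field. For a set $\Sigma$ of these forms, let $L_\Sigma$ be their common zero locus. We have the following properties.
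\begin{enumerate}
\item $L_\Sigma$ is empty or has codimension $|\Sigma|$. If $\Sigma\ne\emptyset$, it meets the closure of the support of $\cF$ in a set of smaller dimension.
\item The immersion $L_\Sigma\to\bP^N$ is transversal to $\mathcal S=SS(\cF)\cup SS(\cK_1)\cup SS(\cK_2)$.
\item Every line in $\bP^N_{\bar k}$ misses one of the axes $\alpha_i=\beta_i=0$.
\end{enumerate}
For (2), note that the projectivization of $\mathcal S$ has dimension at most $N-1$. Passing through a given point while lying in a given hyperplane through it imposes $N$ conditions on a linear subspace. For (3), the lines form a variety of dimension $2N-2$, and each generic axis lowers the dimension by one.

By Proposition \ref{prop:pull} and the induction hypothesis, $R\Gamma(L_{\Sigma,\bar k},\cK)$ is negligible for $\Sigma\ne\emptyset$. By inclusion and exclusion, the cohomology with compact support of $\cK$ is negligible on each stratum of this hyperplane arrangement, except possibly the open one.

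\subsubsection{}
Let $Q=(\bP^1)^M$, with coordinates $x_1,\dots,x_M$. Let $Y\subset\bP^N\times Q$ be defined by the homogeneous forms of the equations $\alpha_i=x_i\beta_i$. Let $\pi\colon Y\to\bP^N$ and $\iota\colon Y\to Q$ be the projections, and put $\cK_j'=R\iota_*\pi^*\cK_j$. For $I\subset\{1,\dots,M\}$, let $Q_I\subset Q$ be the locus where $x_i=\infty$ exactly for $i\in I$.

\begin{lemma}\label{lem:Y}
The scheme $Y$ is smooth, $\pi$ is $\mathcal S$-transversal, and $\iota$ is a closed immersion. At a point of $Q_I$, no non-zero linear combination of the $d(1/x_i)$, $i\in I$, lies in $SS(\cK'_j)$.
\end{lemma}

\begin{proof}
Let $(z,x)$ be a geometric point of $Y$ with $x\in Q_I$. Near this point, $Y$ has equations $e_i=\alpha_i-x_i\beta_i$ for $i\notin I$ and $e_i=\beta_i-x_i^{-1}\alpha_i$ for $i\in I$. Consider a relation
\[
\nu+\sum_i\lambda_i\,de_i=\sum_{i\in I}c_i\,d(1/x_i),\qquad\nu\in\mathcal S_z\cup\{0\}.
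\]
If $i\notin I$ and $\lambda_i\ne0$, the coefficient of $dx_i$ shows that $\beta_i(z)=0$, and hence $\alpha_i(z)=0$. If $i\in I$, then $\beta_i(z)=0$. So the component of the relation along $\bP^N$ expresses $\nu$ through differentials of forms which vanish at $z$. By \ref{pencils}(1) and (2), we get $\nu=0$ and $\lambda=0$, and then $c=0$. In view of \ref{SS}, this proves all the assertions except the one about $\iota$.

Suppose that $\iota$ contracts a subscheme of length $2$ of $Y_{\bar k}$. This subscheme embeds in $\bP^N_{\bar k}$ and spans a line. By \ref{pencils}(3), some $\alpha_i/\beta_i$ maps this line isomorphically to $\bP^1$, a contradiction. So the proper morphism $\iota$ is a closed immersion.
\end{proof}

\subsubsection{}\label{strata}
Let $X',D',\cF',\cG_j'$ be the pull-backs of $X,D,\cF,\cG_j$ by $\pi$, regarded on $Q$. Then $\cK'_j=\cF'\otimes\cG'_j$. The sheaves $\cG_j'$ are bounded by $D'$, and $\cF'$ is wild beyond $2D'$ by Proposition \ref{prop:pull}.

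Over each stratum of the arrangement, $Y\cap Q_I$ is empty or is a product with an affine space. Over the open stratum it is empty for $I\ne\emptyset$, and it maps isomorphically for $I=\emptyset$. Thus, modulo negligible elements,
\begin{equation}\label{eq:strata}
R\Gamma_c(Q_{I,\bar k},\cK')\equiv
\begin{cases}R\Gamma_c(U_{\bar k},\cK)&\text{if }I=\emptyset,\\0&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Deformation by Gaussian sheaves}
\subsubsection{}
Let $k'$ be the perfect closure of $k(a,\xi)$, where $a$ and $\xi$ are $M$-tuples of indeterminates. Let $\mu$ be the coordinate of $\bA^1_{k'}$. Extend $\gamma(\mu a_ix_i)\otimes\cL(\mu^2\xi_ix_i)$ by zero to a sheaf $\cT_i$ on $\bP^1\times\bA^1_{k'}$. Let $\cT=\bigotimes_i\cT_i$ on $Q\times\bA^1_{k'}$. We put
\[
\cA_j=R{\rm pr}_{2*}(\cK'_j\otimes\cT)\in D^b_c(\bA^1_{k'},\Lambda),\qquad\cA=\cA_1-\cA_2.
\]

\begin{proposition}\label{prop:zero}
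The complexes $\cA_j$ are smooth on $\Gm$. As a virtual representation of the absolute Galois group of $k'((\mu))$, the generic stalk of $\cA$ is congruent to $R\Gamma_c(U_{\bar k},\cK)$ modulo negligible elements.
\end{proposition}

\begin{proof}
We take nearby cycles at a closed point of $\bA^1_{k'}$. By Lemma \ref{lem:Y}, the projection $Q\to(\bP^1)^I$ is universally locally acyclic relatively to $\cK_j'$ near $Q_I$. The $\cT_i$ with $i\notin I$ are smooth there. So (E3) and the K\"unneth formula give
\[
\Psi(\cK_j'\otimes\cT)\cong\cK'_j\otimes\bigotimes_i\Psi\cT_i.
\]
For $\mu\ne0$, the Swan conductor of $\cT_i$ at $x_i=\infty$ is constantly $2$. By the theorem of Deligne and Laumon \cite{Lau81}, $\cT_i$ is locally acyclic over $\Gm$. Hence so is $\cK'_j\otimes\cT$, and $\cA_j$ is smooth on $\Gm$.

At $\mu=0$, the complex $\Psi\cT_i$ is $\Lambda$ on $\bA^1$, with trivial Galois action. Let $V_i$ be its stalk at $\infty$. The class of the generic stalk of $\cA$ is
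\[
\sum_I R\Gamma_c(Q_{I,\bar k},\cK')\otimes\bigotimes_{i\in I}V_i.
\]
We conclude by \eqref{eq:strata}.
\end{proof}

\begin{proposition}\label{prop:infty}
As a virtual representation of the absolute Galois group $G$ of $k'((1/\mu))$, the generic stalk of $\cA$ is negligible.
\end{proposition}

\begin{proof}
Let $C_0\subset C$ be completed algebraic closures of $k((1/\mu))$ and $k'((1/\mu))$. We are in the situation of \ref{gauss}, and $(a,\xi)$ is generic over $C_0$. The stalk of $\cA_j$ is $R\Gamma_c(\bA^{M,\an}_C,\cK'_j\otimes\cT_{a,\xi})$.

\emph{Step 1. The complex $\cK'_j\otimes\cT_{a,\xi}$ is acyclic on the region $|x|>1$ of $\bA_C^{M,\an}$.}
Let $x$ be a point of this region, over any test field, and put $\rho=h^2|x|^{-3}$. Let $I$ be the set of $i$ with $|x_i|>1$. As \'etale coordinates $t_i$ of $Q$ at $\bar x$, take the inverses of the standard coordinates for $i\in I$ and the standard coordinates for $i\notin I$. On the ball $B(x,\rho)$ of $Q$, let $v$ and $\tau$ be the increments of the standard coordinates and of $t$. Then $|v|\le\rho|x|^2<h$, so $\gamma(\mu av)$ is constant. For $i\in I$ we have
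\[
|v_i+x_i^2\tau_i|\le|x_i|^3\rho^2,\qquad|\xi_i+a_i^2x_i|=|x_i|.
\]
Since $h^{-2}|x|^4\rho^2<1$, formula \eqref{eq:expand} shows that $\cT_{a,\xi}\cong\cL(\zeta\cdot t)$ on the ball. Here $|\zeta_i|=h^{-2}|x_i|^3$ for $i\in I$, and $|\zeta_i|\le h^{-2}$ for $i\notin I$. Thus $|\zeta|\rho=1$, and the direction of $\zeta\cdot dt$ reduces to a combination of the $dt_i$ with $i\in I$. By Lemmas \ref{lem:Y} and \ref{lem:nonstat}, our complex is acyclic on $B(x,\rho)$. Step 1 follows from Lemma \ref{lem:av}.

\emph{Step 2. Reduction to finitely many balls.}
Let $s>2$ be the exponent for $\cF'$. Choose a radius $r$ with
\[
h<r<1,\qquad r^s<h^2.
\]
Apply Theorem \ref{thm:phase} to $\cK'_1\oplus\cK_2'$, or to its reduction modulo $\mathfrak m$. The balls of radius $h$ on which its twist is not acyclic, over all test fields, lie in finitely many balls of radius $r$ defined over $C$. The smallest such set $\mathfrak B$ of balls is stable under $G$. By Lemma \ref{lem:av} with $\rho=h$, the complexes $\cK'_j\otimes\cT_{a,\xi}$ are acyclic on the complement of these balls in the closed unit polydisc. Together with Step 1, this shows that restriction is a $G$-equivariant isomorphism
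\begin{equation}\label{eq:sum}
R\Gamma_c(\bA^{M,\an}_C,\cK'_j\otimes\cT_{a,\xi})\cong\bigoplus_{B\in\mathfrak B}R\Gamma(B,\cK'_j\otimes\cT_{a,\xi}).
\end{equation}

\emph{Step 3. A ball $B=B(x,r)$ in $\mathfrak B$ with $|D'|(x)\le r$ contributes zero.}
By \eqref{eq:lip}, every point $y$ of $B\setminus D'$ satisfies $|D'|(y)^s\le r^s<h^2$. By \eqref{eq:expand}, the sheaf $\cT_{a,\xi}$ is constant on $B(y,|D'|(y)^s)$. By Proposition \ref{prop:stable}, $\cK'_j$ is acyclic on that ball. Lemma \ref{lem:av} with $\rho=|D'|^s$ shows that $\cK'_j\otimes\cT_{a,\xi}$ is acyclic on $B\setminus D'$. It vanishes on $D'$, so it is acyclic on $B$.

\emph{Step 4. The other balls.}
Let $B\in\mathfrak B$ satisfy $|D'|>r$, and let $Z$ be a connected component of $B\cap X'$. The sheaves $\cG'_j$ are constant on $Z$. So the contribution of $Z$ to \eqref{eq:sum} is
\[
R\Gamma(Z,\cF'\otimes\cT_{a,\xi})\otimes H^0(Z,\cG'_j),
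\]
as a representation of the stabilizer $G_Z$ of $Z$. It has finite dimensional cohomology, being a direct summand of \eqref{eq:sum}. The difference $H^0(Z,\cG_1')-H^0(Z,\cG_2')$ is negligible for $G_Z$, by the assumption on ranks and determinants. Hence the generic stalk of $\cA$ is a sum, over the finitely many orbits of such $Z$, of inductions of negligible elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:zero} and \ref{prop:infty}, $R\Gamma_c(U_{\bar k},\cK)$ has rank $0$. They also show that $\det\cA_1\otimes(\det\cA_2)^{-1}$ extends from $\Gm$ to a smooth sheaf on $\bP^1_{k'}$. Its fiber at $0$ is $\det R\Gamma_c(U_{\bar k},\cK)$, and its fiber at $\infty$ is trivial. A smooth sheaf on $\bP^1_{k'}$ comes from $k'$, so the two fibers are isomorphic.
\end{proof}

\begin{example}\label{ex:sharp}
Let $k=\mathbb F_p$ with $p\nmid2m$. Take $X=\bP^1$, $D=(m+1)\infty$, $\cF=\cL(x^{2m})$ and $\cG_b=\cL(bx^m)$. The sheaves $\cG_b$ are bounded by $D$. The sheaf $\cF$ satisfies \eqref{eq:wild} with $s=(2m+1)/(m+1)$, which tends to $2$ as $m$ grows.

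As $b$ varies, the groups $H^1_c(\bA^1_{\bar k},\cF\otimes\cG_b)$ form a smooth sheaf on $\bA^1$. It is the Fourier transform of $\cL(y^2)\otimes[m]_*\Lambda$, where $y=x^m$. By stationary phase \cite[2.3.3.1]{Lau87}, its inertia representation at infinity is the sum of a tame part and of $m$ tame twists of $\cL(-b^2/4)$. So its determinant is geometrically $\cL(-mb^2/4)$. Hence the twists of $\cF$ by $\cG_1\oplus\cG_{-1}$ and by $\Lambda^2$ have different epsilon factors, although these two sheaves have the same rank and determinant.
\end{example}

\section{Characteristic class with modulus}

\subsection{Construction and proper push-forward}
\subsubsection{}
We keep the assumptions of Corollary \ref{cor:class}. Let $\pi_1^{\rm ab}(X,D)$ be the quotient of $\pi_1^{\rm ab}(U)$ defined in \cite{KeS16}. Its characters are those whose Artin conductor at the generic point of each $D_i$ is at most the multiplicity of $D_i$. This conductor is the non-logarithmic slope \cite{Yat17}. By Proposition \ref{prop:slopes}, these are the characters bounded by $D$. By \cite[Corollary IV]{KeS16}, the map
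\[
\rec\colon{\rm CH}_0(X|D)\to\pi_1^{\rm ab}(X,D)
\]
induces an isomorphism of finite groups on the parts of degree $0$.

\begin{proof}[Proof of Corollary \ref{cor:class}]
For $\cG$ bounded by $D$, put
\[
e(\cG)=\varepsilon(U,\cF\otimes\cG)\cdot\varepsilon(U,\cF)^{-\rank\cG}.
\]
Theorem \ref{thm:main}, applied to $\cG$ and $\det\cG\oplus\Lambda^{\rank\cG-1}$, gives $e(\cG)=e(\det\cG)$. In particular, $e$ is multiplicative on characters. By Pontryagin duality, there is a unique $c\in\pi_1^{\rm ab}(X,D)$ with $e(\chi)=\chi(c)^{-1}$ for all characters $\chi$ of finite order.

For a character $b^{\deg}$ coming from $k$, we have $e(b^{\deg})=b^{-\chi_c(U_{\bar k},\cF)}$. So $\deg c=\chi_c(U_{\bar k},\cF)$ is an integer, and $e(\chi)=\chi(c)^{-1}$ holds for these characters too. Every character of $\pi_1^{\rm ab}(X,D)$ is a product of characters of the two kinds. Since $\deg c$ is an integer, $c$ is the image of a unique element $cc_{X|D}(\cF)$ of ${\rm CH}_0(X|D)$. This proves existence and uniqueness.

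Assertion (1) follows from Theorem \ref{thm:uyz}, because the reciprocity map is injective on ${\rm CH}_0(X)$ \cite{KS83}. For (2), the complex $Rg_*\cF$ is wild beyond $2E$ by Proposition \ref{prop:stable}. If $\cG$ is bounded by $E$, then $g^*\cG$ is bounded by $D$. By the projection formula, $g_*cc_{X|D}(\cF)$ has the property which characterizes $cc_{Y|E}(Rg_*\cF)$.
\end{proof}

\subsection{Artin--Schreier twists}
\subsubsection{}\label{AS}
Now let $k$ be any perfect field of characteristic $p$, and let $X$ be smooth and projective over $k$. Let $D=\sum m_iD_i$ and $R=\sum r_iD_i$ be divisors with $m_i\ge2$ and $r_i>2m_i$. Let $\cF\in D^b_c(X,\Lambda)$ and $f\in\Gamma(X,\cO(R))$. We assume the following.
\begin{enumerate}
\item At each point of $D$, the partial derivatives of $f$ generate an $\cO_X$-module containing $\cO(R)$.
\item The closure in $\bP(T^*X)$ of the lines spanned by $df$ does not meet $\bP(SS(\cF))$ above $D$.
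\item The section $df$ of $T^*U$ meets $SS(\cF)$ in finitely many points.
\end{enumerate}
For a zero cycle $z=\sum n_x[x]$ on $U$, let $\det\cG(z)$ be the product of the characters $(\det\cG_x\circ{\rm tran}_{k(x)/k})^{n_x}$, where ${\rm tran}$ is the Galois transfer.

\begin{theorem}\label{thm:AS}
The complex $\cF\otimes\cL(f)$ on $U$ is wild beyond $2D$. Put $z=(CC(\cF),df)_{T^*U}$. For every smooth sheaf $\cG$ on $U$ bounded by $D$,
\[
\det R\Gamma_c(U_{\bar k},\cF\otimes\cL(f)\otimes\cG)\cong\det R\Gamma_c(U_{\bar k},\cF\otimes\cL(f))^{\otimes\rank\cG}\otimes\det\cG(z).
\]
In the situation of Corollary \ref{cor:class}, we therefore have $cc_{X|D}(\cF\otimes\cL(f))=z$.
\end{theorem}

\begin{proof}
Choose a rational $s>2$ with $R\ge sD$. Let $|df|$ be the maximum of the absolute values of the partial derivatives of $f$. Where $0<|D|<1$, we have $|f|\le|R|^{-1}\le|df|$ by \ref{AS}(1). For $\lambda\in C^\times$, let $W_\lambda\subset U_C^\an$ be the open set where $|D|<1$ and $|R|<|\lambda||D|$. We first show that $\cF\otimes\cL(\lambda f)\otimes\cG$ is acyclic on $W_\lambda$.

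At a point $x$ of $W_\lambda$, put $\rho=|\lambda|^{-1}|df|^{-1}$ and $\delta=|D_{\rm red}|$. Then $\rho<|D|\le\delta^2$. The functions $|D|$ and $|R|$ are constant on the open ball of radius $\delta$ around $x$. So the Taylor coefficients of $f$ of order $j$ are bounded by $|R|^{-1}\delta^{-j}$. On $B(x,\rho)$, the terms of order at least $2$ of $\lambda f$ are therefore bounded by $\rho/\delta^2<1$, and $|df|$ is constant. Thus $\cL(\lambda f)\cong\cL(\zeta\cdot t)$ on this ball, where $\zeta\cdot dt=\lambda\,df(x)$ and $|\zeta|\rho=1$. By \ref{AS}(2) and Lemma \ref{lem:nonstat}, $\cF\otimes\cL(\lambda f)$ is acyclic on $B(x,\rho)$. As $\cG$ is constant there, Lemma \ref{lem:av} proves the claim. For $\lambda=1$ we have $\rho\le|D|^s$, so the same lemma shows that $\cF\otimes\cL(f)$ is wild beyond $2D$.

On $\Gm$, with coordinate $\lambda$, put $\cA_\cG=R{\rm pr}_{2!}(\cF\otimes\cL(\lambda f)\otimes\cG)$. Over a disc on which $|\lambda|$ is constant, we may compute $\cA_\cG$ on the compact set $Z_\lambda=U_C^\an\setminus W_\lambda$. There are three cases.

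If $|\lambda|=1$, then $Z_\lambda$ is the set $|D|=1$, where $|f|\le1$. So $\cA_\cG$ is constant on $B(\lambda,r)$ for $r<1$. Hence $\cA_\cG$ is smooth on $\Gm$.

If $|\lambda|<1$, then $|R|\ge|\lambda||D|\ge|\lambda||R|^{1/s}$ on $Z_\lambda$. Thus $|f|\le|\lambda|^{-s/(s-1)}<|\lambda|^{-2}$ there, and $\cA_\cG$ is constant on $B(\lambda,|\lambda|^2)$. As in the proof of Proposition \ref{prop:slopes}, the non-logarithmic slope of $\det\cA_\cG$ at $0$ is less than $2$. By the Hasse--Arf theorem, $\det\cA_\cG$ is tame at $0$.

If $|\lambda|>1$, then $Z_\lambda$ is again the set $|D|=1$. By (E2), the generic stalk of $\cA_\cG$ at infinity is
\[
R\Gamma\big(U_{\bar k},\Psi(\cF\otimes\cL(\lambda f))\otimes\cG\big).
\]
By (E3) and \cite[1.3.1.2]{Lau87}, these nearby cycles are supported on the finitely many points $x$ of \ref{AS}(3). At such a point, the direct image of $\cF$ under the strict localization of $f$ is constructible and commutes with base change \cite[Proposition 2.8]{Sai17a}. So the stalk at $x$ is the local Fourier transform of the vanishing cycles $R\Phi_x(\cF,f)$. By \cite[2.4.3]{Lau87}, its Euler characteristic is $-\dimtot R\Phi_x(\cF,f)$ (cf.\ \cite{Abe}). By the Milnor formula \cite[Theorem 5.9]{Sai17a}, this is the multiplicity of $x$ in $z$.

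It follows that $\mathcal E=\det\cA_\cG\otimes(\det\cA_\Lambda)^{\otimes-\rank\cG}$ is unramified at infinity, with fiber $\det\cG(z)$. It is smooth on $\Gm$ and tame at $0$, so it is geometrically constant. Comparing its fibers at $1$ and $\infty$ gives the formula.
\end{proof}

\begin{example}
Let $X=\bP^n$, let $H$ be the hyperplane at infinity, and let $f$ and $m$ be as in \eqref{eq:poly}. Take $\cF=\Lambda$, $D=mH$ and $R=dH$. Near a point of $H=\{t=0\}$, write $f=\varphi(t,y)/t^d$. The functions $t^d\partial_{y_i}f$ and $t^{d+1}\partial_tf$ restrict on $H$ to $\partial_{y_i}\varphi$ and $-d\cdot\varphi$. These have no common zero, so \ref{AS}(1) holds. Condition (2) is empty. The critical locus is closed in $\bP^n$ and misses $H$, so (3) holds. Since $CC(\Lambda)$ is $(-1)^n$ times the zero section, Theorem \ref{thm:AS} and Proposition \ref{prop:slopes} give \eqref{eq:poly}.
\end{example}

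\begin{thebibliography}{Ram98}

\bibitem[AS02]{AS02} A.~Abbes and T.~Saito, \emph{Ramification of local fields with imperfect residue fields}, Amer. J. Math. 124 (2002).

\bibitem[AS10]{AS10} A.~Abbes and T.~Saito, \emph{Local Fourier transform and epsilon factors}, Compos. Math. 146 (2010).

\bibitem[Abe]{Abe} T.~Abe, \emph{Ramification theory from homotopical point of view, I}, arXiv:2206.02401.

\bibitem[Bei16]{Bei16} A.~Beilinson, \emph{Constructible sheaves are holonomic}, Selecta Math. 22 (2016).

\bibitem[Ber93]{Ber93} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem[Ber94]{Ber94} V.~Berkovich, \emph{Vanishing cycles for formal schemes}, Invent. Math. 115 (1994).

\bibitem[Del73]{Del73} P.~Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, in Lecture Notes in Math. 349, Springer, 1973.

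\bibitem[DH81]{DH81} P.~Deligne and G.~Henniart, \emph{Sur la variation, par torsion, des constantes locales d'\'equations fonctionnelles de fonctions $L$}, Invent. Math. 64 (1981).

\bibitem[Gui]{Gui} Q.~Guignard, \emph{Geometric local $\varepsilon$-factors in higher dimensions}, arXiv:1908.05888.

\bibitem[HS23]{HS23} D.~Hansen and P.~Scholze, \emph{Relative perversity}, Commun. Amer. Math. Soc. 3 (2023).

\bibitem[KS83]{KS83} K.~Kato and S.~Saito, \emph{Unramified class field theory of arithmetical surfaces}, Ann. of Math. 118 (1983).

\bibitem[KS08]{KS08} K.~Kato and T.~Saito, \emph{Ramification theory for varieties over a perfect field}, Ann. of Math. 168 (2008).

\bibitem[KeS16]{KeS16} M.~Kerz and S.~Saito, \emph{Chow group of $0$-cycles with modulus and higher dimensional class field theory}, Duke Math. J. 165 (2016).

\bibitem[Lau81]{Lau81} G.~Laumon, \emph{Semi-continuit\'e du conducteur de Swan (d'apr\`es P.~Deligne)}, Ast\'erisque 82--83 (1981).

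\bibitem[Lau87]{Lau87} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

\bibitem[Ram98]{Ram98} L.~Ramero, \emph{On a class of \'etale analytic sheaves}, J. Algebraic Geom. 7 (1998).

\bibitem[SS84]{SS84} S.~Saito, \emph{Functional equations of $L$-functions of varieties over finite fields}, J. Fac. Sci. Univ. Tokyo 31 (1984).

\bibitem[Sai93]{Sai93} T.~Saito, \emph{$\varepsilon$-factor of a tamely ramified sheaf on a variety}, Invent. Math. 113 (1993).

\bibitem[Sai17a]{Sai17a} T.~Saito, \emph{The characteristic cycle and the singular support of a constructible sheaf}, Invent. Math. 207 (2017).

\bibitem[Sai17b]{Sai17b} T.~Saito, \emph{Wild ramification and the cotangent bundle}, J. Algebraic Geom. 26 (2017).

\bibitem[SGA4$\frac12$]{SGA} P.~Deligne et al., \emph{Cohomologie \'etale}, Lecture Notes in Math. 569, Springer, 1977.

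\bibitem[Tak]{Tak} D.~Takeuchi, \emph{Characteristic epsilon cycles of $\ell$-adic sheaves on varieties}, arXiv:1911.02269.

\bibitem[UYZ]{UYZ} N.~Umezaki, E.~Yang and Y.~Zhao, \emph{Characteristic class and the epsilon factor of an \'etale sheaf}, arXiv:1701.02841.

\bibitem[Vi09]{Vi09} I.~Vidal, \emph{Formule de torsion pour le facteur epsilon d'un caract\`ere sur une surface}, Manuscripta Math. 130 (2009).

\bibitem[YZ]{YZ} E.~Yang and Y.~Zhao, \emph{On the relative twist formula of $\ell$-adic sheaves}, arXiv:1807.06930.

\bibitem[Yat17]{Yat17} Y.~Yatagawa, \emph{Equality of two non-logarithmic ramification filtrations of abelianized Galois group in positive characteristic}, Doc. Math. 22 (2017).

\end{thebibliography}

\end{document}
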